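\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Der}{\operatorname{Der}}
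\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Vir}{\mathsf{Vir}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Primitive ideals of toroidal Lie algebras]{Primitive ideals of toroidal Lie algebras arising from highest weight modules and evaluation modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all primitive ideals in the enveloping algebras of the full toroidal Lie algebras, in any number of variables, and of the Virasoro algebra. At a nonzero level the central quotient of the enveloping algebra is simple, and the same holds for the extended $2$-toroidal Lie algebras of Chen, Li and Yu. At level zero the primitive ideals are exactly the annihilators of tensor products of a highest weight module with finitely many modules supported at points of the torus. In particular, we obtain an analog of Duflo's theorem for the Witt algebra and for the Lie algebra of vector fields on a torus.
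\end{abstract}

\maketitle

\section{Introduction}

Let $\R=\C[t_0^{\pm1},\dots,t_N^{\pm1}]$ and let $\g$ be a finite-dimensional simple Lie algebra. The universal central extension $\ft(\g)=(\R\ot\g)\oplus\K$ of $\R\ot\g$ is called a toroidal Lie algebra \cite{MRY}. Its representations are usually studied after adding vector fields. Adding all of $\W=\Der\R$ gives the full toroidal Lie algebra $\T(\g)$, which is an affine-Virasoro algebra when $N=0$. When $N=1$, one may instead add the vector fields preserving $t_0^{-\e}t_1^{-1}\rd t_0\wedge\rd t_1$, where $\e\in\Z$. This gives the algebras $\wt\ft(\g)^\e$ of Chen, Li and Yu \cite{CLY}, among which $\wt\ft(\g)^1$ is a toroidal extended affine Lie algebra.

The irreducible modules of these algebras have been found family by family. Highest weight modules of nonzero level were realized through vertex algebras in \cite{B1,B2,CLT,CLY}. The irreducible modules with finite-dimensional weight spaces were classified for $\W$ in \cite{BF} and for $\T(\g)$ in \cite{Pal}. One would like to know how far such families are from exhausting all irreducible modules. A classification up to isomorphism is out of reach even for $\mathfrak{sl}_3$. Following Dixmier \cite{D1}, one therefore asks for the annihilators of the irreducible modules, that is, for the primitive ideals of the enveloping algebra. For finite-dimensional semisimple Lie algebras, Duflo \cite{Du} showed that highest weight modules give all of them.

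The enveloping algebras considered here are not noetherian \cite{SW}, and the earlier work known to us on their ideals concerns one variable. For affine Lie algebras, Chari \cite{C} found the annihilators of Verma modules, and Biswal and Sierra \cite{BS} proved that the central quotients of nonzero level are simple. For the Witt and Virasoro algebras, Conley and Martin \cite{CM} found the annihilators of tensor density modules. Iyudu and Sierra \cite{IS} proved that the central quotients have just infinite growth, and deduced the ascending chain condition for completely prime ideals. Petukhov and Sierra \cite{PS} classified the Poisson primitive ideals of the symmetric algebra, and Pham \cite{Ph} attached a primitive ideal to each of these by the orbit method. To our knowledge, the full set of primitive ideals has not been determined even for the Witt algebra.

In this paper we determine it for $\T(\g)$, for every $N$, and for the Virasoro algebra. The answer has two parts.
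\begin{itemize}
\item There is exactly one primitive ideal of each nonzero level, because the corresponding central quotient is simple. This holds for $\wt\ft(\g)^\e$ as well.
\item The primitive ideals of level zero are the annihilators of the irreducible modules
\[F\ot M_1\ot\cdots\ot M_n,\]
where $F$ is one of at most four fixed highest weight modules and the $M_i$ are modules supported at distinct points of the torus.
\end{itemize}
We also show that the annihilators of the factors are determined up to order. No assumption on weight spaces is made.

The key ingredient is a study of the supports of products of fields. The vertex algebra constructions above rest on locality: the commutator of two fields is supported on the diagonal. Billig and Futorny \cite{BF} found that on a cuspidal module for the Witt algebra even the \emph{product} of two fields is supported on the diagonal (see also \cite{B3}). They used this to build a cover of the module on which functions act. We attach to every prime ideal a \emph{rank}, the least $n$ such that all products of $n+1$ fields are supported on the big diagonal, and we build an $n$-point version of their cover.

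The paper is organized as follows. In Section 2 we introduce the Lie algebras and study their fields. In Section 3 we construct the modules and state the main results, Theorems \ref{th1}, \ref{th2} and \ref{th3}. Section 4 develops the rank and the cover, and shows that a prime ideal is generated by its intersection with the enveloping algebra of the part of finite rank. The main results are proved in Section 5.

All vector spaces are over $\C$, and ideals of associative algebras are two-sided. We write $\U(\fa)$ for the enveloping algebra of $\fa$ and $\U_q(\fa)$ for its standard filtration. For a module $M$ over a Lie algebra containing $\fa$, we write $\Ann_\fa M$ for its annihilator in $\U(\fa)$. We use freely the Jacobson density theorem, and the fact that an irreducible module of countable dimension has only scalar endomorphisms.

\section{Toroidal Lie algebras}

In this section we fix the Lie algebras to be studied and describe their fields.

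\subsection{The Lie algebras $\T(\g)$, $\Vir$ and $\wt\ft(\g)^\e$}
Let $X=(\C^\times)^{N+1}$, $d_i=t_i\frac{\partial}{\partial t_i}$ and $k_i=t_i^{-1}\rd t_i$. Let $\Omega^1=\bigoplus_i\R k_i$ and $\K=\Omega^1/\rd\R$, and denote the class of a form $\alpha$ by $\ov\alpha$. Fix $\mu\in\C$ and a nondegenerate invariant form $\langle\cdot,\cdot\rangle$ on $\g$. The Lie algebra $\T(\g)=\ft(\g)\oplus\W$ is defined by $[\ft(\g),\K]=0$ and
\begin{equation}\label{br}
\begin{split}
&[f\ot u,g\ot v]=fg\ot[u,v]+\langle u,v\rangle\,\ov{g\,\rd f},\\
&[\theta,g\ot v]=\theta(g)\ot v,\qquad[\theta,\ov\alpha]=\ov{\iota_\theta\rd\alpha},\\
&[fd_i,gd_j]=fd_i(g)d_j-gd_j(f)d_i-\mu\,\ov{d_i(g)\,\rd(d_jf)},
\end{split}
\end{equation}
for $f,g\in\R$, $u,v\in\g$, $\theta\in\W$ and $\alpha\in\Omega^1$. By Cartan's formula, $\theta$ acts on $\K$ by the Lie derivative. Let $\pi:\T(\g)\to\W$ be the projection.

Throughout the paper $L$ is one of the following Lie algebras, and $\U=\U(L)$.
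\begin{enumerate}
\item[(A)] $L=\T(\g)$, where $\g$ is simple and $N\ge0$.
\item[(B)] $L=\Vir$, the Virasoro algebra. It is given by \eqref{br} with $N=0$, $\g=0$ and $\mu\neq0$.
\item[(C)] $L=\wt\ft(\g)^\e=\ft(\g)\oplus\mathcal D^\e$, where $\g$ is simple, $N=1$, and $\mathcal D^\e$ consists of the vector fields preserving $\omega=t_0^{1-\e}k_0\wedge k_1$.
\end{enumerate}
The subspace $Z=\bigoplus_i\C k_i$ of $\K$ is central. Hence a primitive ideal of $\U$ contains $k_i-\ell_i$ for a unique $\ell=(\ell_0,\dots,\ell_N)\in\C^{N+1}$, called its \emph{level}.

\subsection{Fields on $L$}
Let $\Diff$ be the algebra of differential operators on $\R$. The \emph{basic fields} are the finitely many maps $\R\to\T(\g)$ given by
\[f\mapsto f\ot u\ \ (u\text{ in a basis of }\g),\qquad f\mapsto\ov{fk_i},\qquad f\mapsto fd_i.\]
A \emph{field} is a linear map $\xi:\R\to L$ that is a finite sum of maps $a\circ D$, with $a$ basic and $D\in\Diff$. One may think of it as the generating function $\sum_\bm\xi(t^\bm)z^{-\bm}$. In case (C), the map $h$ defined by $\iota_{h(f)}\omega=\rd f$ is a field. Let $\CC$ be the space of fields. By \eqref{br},
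\begin{equation}\label{loc}
[\xi(f),\eta(g)]\ \text{ is a finite sum of terms }\ a(Df\cdot D'g)
\end{equation}
for $\xi,\eta\in\CC$, with $a$ basic and $D,D'\in\Diff$. Similarly, $[x,\xi]:f\mapsto[x,\xi(f)]$ is a field for every $x\in L$.

Let $\n_0$ be the centralizer in $L$ of the values of all fields. We have a chain of ideals
\[\n_0\ \subset\ \n_1=\K\ \subset\ \n_2=\ft(\g)\ \subset\ \n_3=L.\]
In cases (A) and (B), $\n_0=Z$. In case (C), an element $\ov\alpha\in\K$ with $\rd\alpha=g\omega$ commutes with all $h(f)$ only if all $g\,\rd f$ are closed, that is, only if $g$ is constant. So in case (C)
\begin{equation}\label{kappa}
Z\subset\n_0\subset Z+\C\kappa,\qquad\text{where }\kappa=\ov{t_0^{1-\e}k_1}.
\end{equation}
Set $\CC_0=0$, and for $j\ge1$ let $\CC_j$ be the space of fields with values in $\n_j$.

Write $\R_r=\R^{\ot r}$ for the ring of functions on $X^r$, on which $\W$ acts diagonally. Let $\fd_{il}\subset\R_r$ be the ideal of the diagonal $p_i=p_l$. Set $\fd_r=\prod_{i<l}\fd_{il}$, and let $\Delta_r\subset X^r$ be its zero set. Both $\Delta_0$ and $\Delta_1$ are empty.

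\begin{lem}\label{free}
Let $\mathcal N$ be a finitely generated $\R_r$-module. Suppose that for every value $x$ of a field there is a linear operator $\nabla$ on $\mathcal N$ with
\[\nabla(\phi G)=\nabla(\phi)G+\phi\,(\pi(x)G)\qquad(\phi\in\mathcal N,\ G\in\R_r).\]
Then $\mathcal N$ is locally free on $X^r\setminus\Delta_r$. In particular, its torsion is killed by a power of $\fd_r$.
\end{lem}

\begin{proof}
The Fitting ideals of $\mathcal N$ are stable under the vector fields $\pi(x)$. These span the tangent space at every point outside $\Delta_r$, because a function may have prescribed values and differentials at finitely many points. A nonzero stable ideal cannot vanish at such a point, since differentiation would lower its order of vanishing. So each Fitting ideal is either zero or the unit ideal outside $\Delta_r$.
\end{proof}

Let $\mathcal E$ be the algebra of operators on $\CC$ generated by $\xi\mapsto\xi\circ D$ and $\xi\mapsto[x,\xi]$, where $D\in\Diff$ and $x$ is a value of a field.

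\begin{prop}\label{layers}
Let $0\le j\le2$, with $j=0$ in case {\rm(C)}, and assume $\CC_{j+1}\ne\CC_j$.
\begin{enumerate}
\item $\CC_{j+1}/\CC_j$ is an irreducible $\mathcal E$-module, and it lies in every nonzero submodule of $\CC/\CC_j$.
\item If $x\in L$ and $[x,\xi]\in\CC_j$ for all $\xi\in\CC$, then $x\in\n_j$.
\end{enumerate}
\end{prop}

\begin{proof}
For $j=0$, part (2) is the definition of $\n_0$. For $j>0$ it holds because $L/\n_j$ has no center and is spanned by values of fields.

We turn to (1). We first prove that $\CC_{j+1}/\CC_j$ is irreducible, now allowing $j=1$ in case (C) too. Let $K$ be a submodule of $\CC$ containing some $\xi\in\CC_{j+1}\setminus\CC_j$. For $b\in\CC$, the field
\begin{equation}\label{poly}
f\mapsto[b(t^\bm),\xi(t^{-\bm}f)]
\end{equation}
lies in $K$ and is polynomial in $\bm$. So its homogeneous components lie in $K$. For a nonzero differential operator $D$, the top component in $\bm$ of $t^\bm Dt^{-\bm}$ is multiplication by a nonzero symbol $\sigma_D(\bm)$. We compute the top component of \eqref{poly} modulo $\CC_j$.

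Let $j=0$, and write $\xi(f)=\ov{Df}$ with $D:\R\to\Omega^1$. If $N=0$, integration by parts shows that $\xi(f)=\ov{f\beta}$ for some $\beta\ne0$. If $N\ge1$, then $D'=\rd\circ D$ is nonzero. Indeed, otherwise $D=\rd\circ D''$ by the exactness of the Koszul complex, and $\xi=0$. Choose $b$ with $b(t^\bm)=t^\bm\theta_\bm$, where $\theta_\bm=d_i$ in case (A), and $\theta_\bm=t_0^{\e-1}(m_1d_0-m_0d_1)$ in case (C), where $b=h$. The top component is $f\mapsto\ov{f\,\iota_{\theta_\bm}\sigma_{D'}(\bm)}$.

Let $j=1$, so that $\xi$ is given by $D:\R\to\R\ot\g$. For $b(f)=f\ot u$, the top component is $f\mapsto f[u,\sigma_D(\bm)]$.

Let $j=2$, so that $\xi$ is given by $D:\R\to\W$. Write $\sigma=\sigma_D(\bm)$ and $\langle\bm,d_l\rangle=m_l$. For $b(f)=fd_i$, the top component is $f\mapsto-f(m_i\sigma+\langle\bm,\sigma\rangle d_i)$. If this vanished for all $i$, pairing with $\bm$ would give $\langle\bm,\sigma\rangle=0$, and then $\sigma=0$.

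In each case $K+\CC_j$ contains a field $f\mapsto f\beta$ with $\beta\ne0$ in $\Omega^1$, $\R\ot\g$ or $\W$, respectively. The $\beta$ giving fields in $K+\CC_j$ form an $\R$-submodule. It is stable under Lie derivatives along values of fields, and under $\g$ when $j=1$. By Lemma \ref{free}, applied to the quotient, it is a subbundle. Its fiber at a point is stable under $\g$ when $j=1$, and under the linear parts of the vector fields vanishing there, which include $\mathfrak{sl}_{N+1}$. So the subbundle is the whole bundle, and $K+\CC_j\supset\CC_{j+1}$.

It remains to move down the chain. Let $\g\ne0$. If $K\not\subset\CC_2$, a bracket with a suitable element of $\R\ot\g$ gives an element of $K$ in $\CC_2\setminus\CC_1$. If $K$ has such an element, then $K+\CC_1\supset\CC_2$. As $[\ft(\g),\K]=0$, the submodule $K$ then contains the nonzero field $f\mapsto[t_0\ot u,f\ot u]=\langle u,u\rangle\ov{f\,\rd t_0}$ of $\CC_1$, where $\langle u,u\rangle\ne0$. In case (B), if $K\not\subset\CC_1$ then $K+\CC_1=\CC$. Hence $K$ contains $f\mapsto[t_0^md_0,t_0^{-m}fd_0]$, whose coefficient of $m^3$ is the nonzero field $f\mapsto\mu\ov{fk_0}$. This proves (1).
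\end{proof}

\section{Realization of primitive ideals}

In this section we construct a family of irreducible modules and state the main results.

\subsection{Evaluation modules and highest weight modules}
In this subsection $L$ is of type (A) or (B). For $p\in X$ with maximal ideal $\fm_p$, and for $s\ge1$, set
\[L_p=\ft(\g)\oplus\fm_p\W,\qquad L_p^{(s)}=(\fm_p^s\ot\g)\oplus\ov{\fm_p^s\Omega^1}\oplus\fm_p^{s+1}\W.\]
By \eqref{br}, $L_p^{(s)}$ is an ideal of finite codimension in $L_p$. It contains $Z$, since a closed form is exact to any finite order at $p$. For a module $V$ over the finite-dimensional Lie algebra $\h_p^s=L_p/L_p^{(s)}$, set
\[T_p(V)=\U\ot_{\U(L_p)}V=\C[d]\ot V,\qquad\C[d]=\C[d_0,\dots,d_N].\]
Each vector of $T_p(V)$ is killed by $L_p^{(s')}$ for some $s'$.

Let $S^\bm$ be the substitution $d_i\mapsto d_i-m_i$, and let $\A$ be the algebra of operators on $\C[d]$ generated by the $S^\bm$ and the multiplications. It acts irreducibly. Put $z_i=\log(t_i/t_i(p))$ and $\tau^\bm=t^\bm/t^\bm(p)=\exp(\sum m_iz_i)$. For a basic field $a$, put $\bar a=d_i$ and $\bar a(\bm)=m_i$ if $a(f)=fd_i$. For the other basic fields, put both equal to $0$. The class $\rho_a(\bm)\in\h_p^s$ of $a(\tau^\bm)-\bar a$ is a polynomial in $\bm$, and these classes span $\h_p^s$. Since $[d_i,a(\tau^\bm)]=m_ia(\tau^\bm)$, on $T_p(V)$ we have
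\begin{align}
a(\tau^\bm)&=(\bar a+\rho_a(\bm))S^\bm,\label{act1}\\
a(\tau^\bm)\,b(\tau^{\bn-\bm})&=(\bar a+\rho_a(\bm))\big(\bar b-\bar b(\bm)+\rho_b(\bn-\bm)\big)S^\bn.\label{act2}
\end{align}
Thus $\U$ acts through a homomorphism to $\A\ot\U(\h_p^s)$. In particular, the annihilator of $T_p(V)$ depends only on that of $V$. It is stable under $\operatorname{ad}d_i$, hence graded, so it does not change when $p$ is translated.

Call $V$ \emph{exceptional} if it is an exterior power of the tangent space $\W/\fm_p\W$, with $\ft(\g)$ acting trivially. Rudakov \cite{R} proved that $T_p(V)$ then has finite length. The next lemma extends the usual irreducibility argument for tensor modules.

\begin{lem}\label{cond}
Let $Q$ be a proper semiprime ideal of $\Lambda=\U(\h_p^s)$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] The image of $\U$ in $\A\ot\Lambda/Q$ contains $\A\ot\fc$ for some nonzero ideal $\fc$ of $\Lambda/Q$.
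\item[(ii)] $\Lambda/Q$ is finite-dimensional, and all its irreducible modules are exceptional.
\end{enumerate}
\end{lem}

\begin{proof}
The image contains $\C[d]\ot1$. By \eqref{act1}, the elements $c$ such that it contains $\A\ot c$ form an ideal. So (i) follows once we find $c\ne0$ such that the image contains $S^\bn\ot c$ for all $\bn$.

If $L_p$ maps to zero in $\Lambda/Q$, then (ii) holds. Otherwise let $j\geq1$ be minimal such that $\n_j\cap L_p$ has nonzero image. Let $q$ be the maximal degree of $\rho_a$ modulo $Q$ among the basic fields $a\in\CC_j$, and let $\rho_a^q$ be the component of degree $q$.

If $j\le2$ and $q=0$, we take $c=\rho_a$ by \eqref{act1}. Suppose $j\le2$ and $q\ge1$, or $j=3$ and $q\ge2$. The component of degree $2q$ in $\bm$ of \eqref{act2}, with $b=a$, is $\pm S^\bn\ot\rho_a^q(\bm)^2$. The elements $\rho^q_a(\bm)$ span the image of $\ov{\fm_p^q\Omega^1}$, $\fm_p^q\ot\g$ or $\fm_p^q\W$. This is a nonzero abelian ideal in the image of $L_p$. If all the squares were zero, it would generate a nilpotent ideal of $\Lambda/Q$, which is impossible. So (i) holds.

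Finally let $j=3$ and $q\le1$. Then $\Lambda/Q$ is a quotient of $\U(\mathfrak{gl}_{N+1})$, with generators $e_{li}=z_ld_i$. Take $a(f)=b(f)=fd_i$ in \eqref{act2}, and evaluate the quadratic component at the $l$-th unit vector. We get $-S^\bn\ot e_{li}(e_{li}+\delta_{li})$. If all these vanish, then $\Lambda/Q$ is finite-dimensional by the PBW theorem, and all weights have entries $0$ or $-1$. This is (ii).
\end{proof}

If $V$ is irreducible and (i) holds for $Q=\Ann V$, then $T_p(V)$ is irreducible by the density theorem. In particular, this is so for every irreducible $V$ that is not exceptional.

\begin{dfn}
A \emph{point module} at $p$ is a composition factor of $T_p(V)$, where $V$ is an irreducible $\h_p^s$-module for some $s$. An \emph{evaluation module} is a tensor product $M_1\ot\cdots\ot M_n$, $n\ge0$, of point modules at distinct points.
\end{dfn}

Grade $L$ by the degree in $t_0$. A module is \emph{restricted} if each vector is killed by all components of sufficiently large degree. For each member $\n$ of the chain $Z\subset\K\subset\ft(\g)\subset L$, we fix an irreducible restricted module $F_\n$ that is killed by $\n$ and by no larger member. Thus $F_L=\C$.

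For $\n\ne L$ one can take $F_\n$ to be a highest weight module, as follows. Pick $y\ne0$ of degree zero in $\n'/\n$, where $\n'$ is the next larger member. Since $1-y$ is not left invertible in the enveloping algebra, the degree zero part of $L/\n$ has an irreducible module with a nonzero vector fixed by $y$. Let the positive part act on it by zero, induce to $L/\n$, and take an irreducible quotient.

The argument of the next lemma is familiar for affine algebras (cf.\ \cite{Li}).

\begin{lem}\label{sep}
Let $F$ be restricted, let $p_1,\dots,p_n$ be distinct, and let $M_i$ be a module in which each vector is killed by some $L_{p_i}^{(s)}$. Then every submodule of $F\ot M_1\ot\cdots\ot M_n$ is stable under the action of $L$ on each factor separately. In particular, $F_\n\ot M$ is irreducible for every evaluation module $M$.
\end{lem}

\begin{proof}
The polynomial $g=\prod_i(t_0-t_0(p_i))^{s+1}$ is invertible in $\C((t_0))$. So each $f\in\R$ agrees with some $f'\in g\R$ up to arbitrarily high powers of $t_0$. Let $a$ be basic. On a given vector, and for suitable $s$ and $f'$, the element $a(f')$ acts as $a(f)$ on $F$ and as zero on each $M_i$. The factors $M_i$ are separated from each other by the Chinese remainder theorem.
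\end{proof}

\subsection{The main results}
The following three theorems are proved in Section 5.

\begin{thm}\label{th1}
Let $L$ be of type {\rm(A)}, {\rm(B)} or {\rm(C)}, and let $0\neq\ell\in\C^{N+1}$. Then the algebra $\U/(k_0-\ell_0,\dots,k_N-\ell_N)$ is simple.
\end{thm}

\begin{thm}\label{th2}
Let $L$ be of type {\rm(A)} or {\rm(B)}. The primitive ideals of $\U$ of level zero are exactly the ideals
\[P(\n,M):=\Ann_L(F_\n\ot M),\]
where $\n\in\{Z,\K,\ft(\g),L\}$ and $M$ is an evaluation module. Moreover, $P(\n,M)=\U\cdot\Ann_\n M$.
\end{thm}

By the last formula, we may delete the factors of $M$ on which $\n$ acts trivially.

\begin{thm}\label{th3}
Let $L$ be of type {\rm(A)} or {\rm(B)}.
\begin{enumerate}
\item Let $M=M_1\ot\cdots\ot M_n$ and $M'=M'_1\ot\cdots\ot M'_{n'}$ be evaluation modules, where $\n$ acts nontrivially on each $M_i$ and $\n'$ on each $M'_i$. Then $P(\n,M)=P(\n',M')$ if and only if $\n=\n'$, $n=n'$ and, after reordering, $\Ann_\n M_i=\Ann_\n M_i'$ for all $i$.
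\item Let $V,V'$ be irreducible $\h_p^s$-modules, not both exceptional. Then $T_p(V)$ and $T_p(V')$ have the same annihilator if and only if $V$ and $V'$ do.
\end{enumerate}
\end{thm}

\begin{cor}\label{acc}
If $L$ is of type {\rm(A)} or {\rm(B)}, then $\U$ satisfies the ascending chain condition on prime ideals.
\end{cor}

Taking the ideals that contain $\ft(\g)$, we find that every nonzero primitive ideal of $\U(\W)$ is the annihilator of an evaluation module. For $N=0$ the result can be made more explicit. Let $\h^s=z\C[z]\partial_z/z^{s+1}\C[z]\partial_z$. We identify an ideal of $\U(\h^s)$ with its preimage in $\U(\h^{s+1})$.

\begin{cor}\label{witt}
Let $\W$ be the Witt algebra. The nonzero primitive ideals of $\U(\W)$ correspond bijectively to the finite multisets of primitive ideals of the algebras $\U(\h^s)$, $s\ge1$, other than the augmentation ideal. Each of them is completely prime. Each is also the annihilator of an irreducible module induced from a character of a subalgebra of finite codimension.
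\end{cor}

\begin{rem}
By Theorem \ref{th1}, each $\wt\ft(\g)^\e$-module constructed in \cite{CLY} has annihilator generated by $k_1$ and $k_0-\ell_0$, where $\ell_0\ne0$ is the scalar by which $k_0$ acts. Every other irreducible module of the same level has this annihilator too. We do not treat the primitive ideals of level zero in case (C).
\end{rem}

\section{Basics on products of fields}

In this section $P$ is a prime ideal of $\U$ and $B=\U/P$. In case (C), only the indices $j=0,1$ are used. If $J\subset B$ is a nonzero subspace stable under $\operatorname{ad}L$, then $BJ=JB$ is a nonzero ideal. Hence
\begin{equation}\label{prime}
Jb=0\ \text{ or }\ bJ=0\quad\Longrightarrow\quad b=0\qquad(b\in B).
\end{equation}

\subsection{Supports and rank}
An \emph{$r$-point field} is a linear map $\phi:\R_r\to B$. Thus the $0$-point fields are the elements of $B$, and each $\xi\in\CC$ gives a $1$-point field. The $r$-point fields form a right module over $\Diff^{\ot r}\supset\R_r$, by $\phi D=\phi\circ D$. The product of an $r$-point field and an $r'$-point field is the $(r+r')$-point field
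\[(\phi\psi)(G\ot H)=\phi(G)\psi(H).\]
When we reorder the factors of a product, each factor keeps its variable.

The \emph{support} of $\phi$ is the zero set in $X^r$ of its annihilator in $\R_r$. We call $\phi$ \emph{negligible} if this annihilator is nonzero. The support of a sum lies in the union of the supports, and the support of $\phi\psi$ lies in their product. Applying a differential operator does not enlarge the support. By \eqref{loc}, the commutator of two fields is supported on the diagonal. So reordering a product of $r$ fields changes it by a field supported in $\Delta_r$.

\begin{dfn}
The \emph{rank} of $\CC_j$ in $B$ is the least $n\ge0$ such that every product of $n+1$ fields from $\CC_j$ is negligible. It is $\infty$ if there is no such $n$.
\end{dfn}

The rank of $\CC_0$ is $0$. For $x\in L$, set $x\star\phi=[x,\phi]-\phi\circ\pi(x)$. This operation is a derivation of the product of fields. It satisfies the Leibniz rule of Lemma \ref{free}, and therefore it preserves negligibility.

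Let $E$ be the space of fields whose components in $\R\ot\g$ and $\W$ have order zero, and whose component in $\K$ has order at most one. By \eqref{br}, $E_j=E\cap\CC_j$ is a finitely generated $\star$-stable $\R$-module. It contains the basic fields in $\CC_j$, and it generates $\CC_j$ over $\Diff$. Let $E_j^r$ be the span of the products of $r$ fields from $E_j$, with $E_j^0=\C$, and set
\[J_j(r,s)=\operatorname{Span}\{\phi(G)\mid\phi\in E_j^r,\ G\in\fd_r^s\}\subset B.\]
This subspace is stable under $\operatorname{ad}L$. By Lemma \ref{free},
\begin{equation}\label{rank}
\CC_j\text{ has rank less than }r\iff J_j(r,s)=0\text{ for some }s.
\end{equation}

Suppose $\CC_j$ has rank $n$. In a product of fields and elements of $B$, we can move the elements of $B$ to the left, because $[L,\CC_i]\subset\CC_i$ for all $i$. This gives:
\begin{enumerate}
\item[$(*)$] A product of fields and elements of $B$ that contains $n+1$ fields from $\CC_j$ is negligible. If it contains no other fields, it is supported in $\Delta_{n+1}$.
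\end{enumerate}

\subsection{The $n$-point cover}
Assume that $\CC_j$ has finite rank $n$, and fix $s\geq1$ with $J_j(n+1,s)=0$. Put
\[\n=\n_j,\quad P_\n=P\cap\U(\n),\quad B_\n=\U(\n)/P_\n,\quad\M_0=E_j^n\,\fd_n^s,\quad\M=B_\n\M_0.\]
So $\M$ is a space of $n$-point fields with commuting actions of $B_\n$ and $\R_n$. An ideal of $B_\n$ or $\U(\n)$ is \emph{stable} if it is stable under $\operatorname{ad}L$. By \eqref{prime}, a product of nonzero stable ideals of $B_\n$ is nonzero.

\begin{prop}\label{cover}
\begin{enumerate}
\item Each $\M_q=\U_q(\n)\M_0$ is a finitely generated $\star$-stable $\R_n$-module.
\item If $b\in B_\n$ and all fields in $b\M_0$ are negligible, then $b=0$.
\item Let $j\ge1$ and $\bp=(p_1,\dots,p_n)\notin\Delta_n$, and put $\mathfrak i=\prod_i\fm_{p_i}$. The fiber $\M_\bp$ of $\M$ at $\bp$ is a $B_\n$-module generated by vectors that are killed by $a(\mathfrak i^s)$ for all basic $a\in\CC_j$. No nonzero stable ideal of $B_\n$ kills $\M_\bp$.
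\end{enumerate}
\end{prop}

\begin{proof}
(1) Stability is clear, and so is the case $j=0$. Let $j\ge1$. The Lie algebra $\n\ot\R_n$ acts on $\M$. It is the sum of the images of $\R\ot\R_n$ under the basic fields in $\CC_j$. Number the first variable by $0$, and let $\mathfrak e=\prod_i\fd_{0i}^s\subset\R\ot\R_n$. Since $\mathfrak e\,\fd_n^s=\fd_{n+1}^s$, the images of $\mathfrak e$ kill $\M_0$. As $(\R\ot\R_n)/\mathfrak e$ is finite over $\R_n$, these images span a submodule of $\n\ot\R_n$ with a finitely generated quotient $C$. By the PBW theorem, $\M_q/\M_{q-1}$ is a quotient of $S^q_{\R_n}(C)\ot_{\R_n}\M_0$.

(2) By (1) and Lemma \ref{free}, $b\M_0$ is killed by a power of $\fd_n$. So $b\,J_j(n,s')=0$ for some $s'$. Now use \eqref{rank} and \eqref{prime}.

(3) Setting the last $n$ variables equal to $\bp$ maps $\mathfrak e$ onto $\mathfrak i^s$, which gives the first assertion. Let $I$ be a stable ideal that kills $\M_\bp$, and put $\mathcal N=I\M\cap\M_q$. This module is $\star$-stable, so $\M_{q'}/\mathcal N$ is locally free at $\bp$ for all $q'\ge q$. Hence the fiber of $\mathcal N$ at $\bp$ embeds in that of each $\M_{q'}$, and therefore in $\M_\bp$. Its image there is zero, so $\mathcal N$ is a torsion module. As $q$ is arbitrary, (2) gives $I=0$.
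\end{proof}

\begin{cor}\label{level}
If $\CC_1$ has finite rank in $B$, then $Z\subset P$.
\end{cor}

\begin{proof}
Each $k_i$ lies in $\rd\R+\mathfrak i^s\Omega^1$, so it kills the generators of $\M_\bp$. Being central, it kills $\M_\bp$. Apply Proposition \ref{cover}(3) to the ideal it generates.
\end{proof}

\subsection{Ideals that come from $\n$}
The next proposition is the main step. The lowering of degrees by repeated commutators in its proof is in the spirit of \cite{IS,BS}.

\begin{prop}\label{dich}
Let $0\le j\le2$, with $j=0$ in case {\rm(C)}. If $\CC_j$ has finite rank and $\CC_{j+1}$ has infinite rank in $B$, then $P=\U P_\n$, where $\n=\n_j$.
\end{prop}

\begin{proof}
Keep the notation of Section 4.2, and suppose that there is an element $u\in P\setminus\U P_\n$. By the PBW theorem we may assume
\[u=\sum_\alpha x_{\alpha1}\cdots x_{\alpha r}b_\alpha+u',\qquad x_{\alpha i}\in L,\quad b_\alpha\in\U(\n),\quad u'\in\U_{r-1}(L)\U(\n),\]
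where the tensor
\begin{equation}\label{symb}
\sum_\alpha\sum_{\sigma\in S_r}x_{\alpha\sigma(1)}\ot\cdots\ot x_{\alpha\sigma(r)}\ot b_\alpha\in(L/\n)^{\ot r}\ot B_\n
\end{equation}
is nonzero. Here $r\ge1$, because $P\cap\U(\n)=P_\n$.

Multiplication sends $\CC^{\ot r}\ot\M$ to $(r+n)$-point fields. Let $\mathcal N$ be the space of tensors whose product is negligible, and let $\ov\M$ be $\M$ modulo its negligible elements. By $(*)$, $\mathcal N$ is the preimage of a subspace
\[\ov{\mathcal N}\subset(\CC/\CC_j)^{\ot r}\ot\ov\M.\]

\smallskip\noindent\emph{Step 1: $\ov{\mathcal N}\ne0$.}
For $\xi_1,\dots,\xi_r\in\CC$ and $\phi\in\M_0$, the field $[\xi_1,[\dots[\xi_r,u]\dots]]\,\phi$ is zero in $B$. Expand it by the Leibniz rule. A term in which two of the $\xi_i$ hit the same factor is negligible by locality. A term in which some $\xi_i$ hits a factor from $\n$ is negligible by $(*)$. In the other terms, the $\xi_i$ hit the $r$ factors $x_{\alpha l}$ bijectively. After reordering, we see that $\ov{\mathcal N}$ contains the image of \eqref{symb} under the tensor product of the maps
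\[x\mapsto[\xi_i,x]\in\CC/\CC_j\quad(1\le i\le r),\qquad b\mapsto b\phi\in\ov\M.\]
As $\xi_i$ and $\phi$ vary, these maps are jointly injective on $L/\n$ and on $B_\n$, by Propositions \ref{layers}(2) and \ref{cover}(2). So one of these images is nonzero.

\smallskip\noindent\emph{Step 2: $\mathcal N$ is stable under $\mathcal E$ acting on any one of the first $r$ factors.}
This is clear for differential operators. Take an element of $\mathcal N$, and let $\Phi$ be its product, so that $\Phi G=0$ for some $G\ne0$. Denote its variables by $w_1,\dots,w_r$ and $\bp\in X^n$. Take $\xi\in\CC$ in a new variable $w$. Then
\[[\xi,\Phi]=\Psi_1+\dots+\Psi_r+\Psi',\]
where the bracket hits the $i$-th field in $\Psi_i$ and hits the factor from $\M$ in $\Psi'$. By locality, $\Psi_i$ is supported on $w=w_i$. By locality and $(*)$, $\Psi'$ is supported where $(w,\bp)\in\Delta_{1+n}$. The sum is killed by $G$. Hence the support of $\Psi_i$ lies in
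\[\{w=w_i\}\cap\Big(\{G=0\}\cup\bigcup_{l\ne i}\{w=w_l\}\cup\{(w,\bp)\in\Delta_{1+n}\}\Big).\]
Forgetting $w$ maps this set into $\{G=0\}\cup\Delta_{r+n}$. So $\Psi_i$ is killed by a nonzero function that does not depend on $w$. Evaluating the variable $w$ at $f\in\R$ shows that $\mathcal N$ is stable under $\operatorname{ad}\xi(f)$ acting on the $i$-th factor.

\smallskip\noindent\emph{Step 3.}
For any vector space $C$, Proposition \ref{layers}(1) shows that a nonzero $\mathcal E$-submodule of $(\CC/\CC_j)\ot C$ contains $(\CC_{j+1}/\CC_j)\ot c$ for some $c\ne0$. Apply this to the $r$ factors in turn. It follows that the $\star$-stable $\R_n$-module
\[\M'=\{\psi\in\M\mid\eta_1\cdots\eta_r\psi\text{ is negligible for all }\eta_i\in\CC_{j+1}\}\]
contains a non-negligible element $\psi$, say in $\M_q$. The span of $E_{j+1}^r(\M'\cap\M_q)$ is a finitely generated $\star$-stable torsion module. By Lemma \ref{free}, all the fields $\eta_1\cdots\eta_r\psi$ are supported in $\Delta_{r+n}$.

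Now take $r+n$ fields $\eta_i\in E_{j+1}$, and points $\mathbf w\in X^{r+n}\setminus\Delta_{r+n}$ and $\bp\in X^n\setminus\Delta_n$. At least $r$ of the $w_i$ differ from all the $p_l$. Reorder the $\eta_i$ so that the corresponding $r$ fields come last. This shows that $(\mathbf w,\bp)$ is not in the support of $\eta_1\cdots\eta_{r+n}\psi$. Hence, for large $s'$,
\[J_{j+1}(r+n,s')\cdot\psi(\fd_n^{s'})=0.\]
Since $\psi$ is not negligible, $\psi(\fd_n^{s'})\ne0$. By \eqref{prime} and \eqref{rank}, $\CC_{j+1}$ has finite rank. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}

\subsection{Two lemmas on primitive algebras}
Call an algebra \emph{countably separated} if some countable set of nonzero elements meets every nonzero ideal. The arguments in this subsection are standard and go back to Martindale and Dixmier (cf.\ \cite{D2}).

\begin{lem}\label{count}
Let $B$ be a primitive algebra of countable dimension. Then $B$ is countably separated. Moreover, for any algebra $C$, every nonzero ideal of $B\ot C$ contains a nonzero element $b\ot c$.
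\end{lem}

\begin{proof}
Let $B'$ be a form of $B$ over a subfield $\mathbb F\subset\C$, and let $C$ be an $\mathbb F$-algebra. In a nonzero ideal of $B'\ot_{\mathbb F}C$, take a nonzero element $u=\sum b_i\ot c_i$ with the fewest terms. For $y\in B'$, the element $b_1yu-uyb_1$ has fewer terms. So $b_1yb_i=b_iyb_1$ for all $y\in B'$, hence for all $y\in B$. By the density theorem, $b_i\in\C b_1\cap B'=\mathbb Fb_1$. Thus $u$ has one term. For the first assertion take $\mathbb F$ countable and $C=\C$. For the second take $\mathbb F=\C$.
\end{proof}

We use the Dixmier--Moeglin theorem \cite{D2,M} in the following form. If $\h$ is a finite-dimensional Lie algebra and $Q$ is a prime ideal of $\U(\h)$, then $Q$ is primitive if and only if the Goldie quotient ring $\operatorname{Fr}(\U(\h)/Q)$ has center $\C$.

\begin{lem}\label{prod}
Let $\h_1,\dots,\h_n$ be finite-dimensional Lie algebras, and let $Q$ be a prime ideal of $\U(\bigoplus\h_i)$ with countably separated quotient $C$. Then $Q=\Ann(V_1\ot\cdots\ot V_n)$ for some irreducible $\h_i$-modules $V_i$.
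\end{lem}

\begin{proof}
Suppose that the center of $\operatorname{Fr}(C)$ contains a non-scalar $\zeta$, which is then transcendental. The ideal $\fb=\{b\in C\mid\zeta b\in C\}$ is nonzero. So some $b\ne0$ lies in $(\zeta-\lambda)\fb$ for uncountably many $\lambda\in\C$. The corresponding elements $(\zeta-\lambda)^{-1}b$ of $C$ are linearly independent, which is impossible. Thus the center is $\C$.

Let $C_1$ and $C'$ be the images of $\U(\h_1)$ and $\U(\bigoplus_{i>1}\h_i)$. They commute and generate $C$, so they are prime. The elements $y\in C$ with $yb=0$ for some regular element $b$ of $C_1$ form an ideal. This ideal contains no regular element of $C$, so it is zero by Goldie's theorem. The same holds on the other side. Hence $\operatorname{Fr}(C_1)\subset\operatorname{Fr}(C)$, and the center of $\operatorname{Fr}(C_1)$ is $\C$. The same is true of $C'$. So $C_1$ is primitive. By Lemma \ref{count} and the primeness of $C$, the map $C_1\ot C'\to C$ is injective. Since $\operatorname{Fr}(C')$ has center $\C$, we can repeat this paragraph for $C'$.
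\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $P$ be a maximal ideal of $\U$ containing all $k_i-\ell_i$. By Corollary \ref{level}, $\CC_1$ has infinite rank in $\U/P$. By Proposition \ref{dich}, $P$ is generated by the proper stable ideal $P\cap\U(\n_0)$. If $\n_0=Z$, this ideal is generated by the $k_i-\ell_i$.

Otherwise, by \eqref{kappa}, we are in case (C) with $\e\ne1$, and $\U(\n_0)/(k_0-\ell_0,k_1-\ell_1)=\C[\kappa]$. The elements $t_0^{\e-1}d_0$ and $t_0^{\e-1}d_1$ of $L$ act on this ring as $(1-\e)\ell_1\partial_\kappa$ and $(\e-1)\ell_0\partial_\kappa$. So it has no nonzero proper stable ideal. In both cases $P=(k_0-\ell_0,\dots,k_N-\ell_N)$. \qed

\subsection{Proof of Theorem \ref{th2}}
We first compute $P=P(\n,M)$, which is primitive by Lemma \ref{sep}. Let $M$ have $n$ factors, and let $j$ be the largest index with $\n_j=\n$. Since $\n F_\n=0$, we have $P_\n=\Ann_\n M$.

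The expression \eqref{act2} is polynomial in $\bm$, of bounded degree. This says that on a point module, a product of two fields is supported on the diagonal. When a product of $n+1$ fields acts on $M$, each term has two fields acting on the same factor. So $\CC_j$ has rank at most $n$ in $\U/P$.

Let $j<3$, and suppose that $\CC_{j+1}$ has finite rank. Then for some $r$, each product $\phi=a_1\cdots a_r$ of basic fields from $\CC_{j+1}$ is killed by a nonzero polynomial $G$ in the $t_0$-coordinates of the $r$ variables. Fix $0\ne w\in M$, and a nonzero $g\in\C[t_0]$ with $a_i(g\R)w=0$ for all $i$. We may assume that $G$ is divisible by $g$ in each variable. Applying $\phi G$ to $v\ot w$ shows that $\phi G$ kills every $v\in F_\n$.

Fix the exponents of $t_1,\dots,t_N$ in each variable. Since $F_\n$ is restricted, the generating function of $\phi v$ is an iterated Laurent series in the remaining $r$ variables. Multiplication by a nonzero Laurent polynomial is injective on such series, so $\phi v=0$. Hence $\n_{j+1}^rF_\n=0$, whereas $\n_{j+1}F_\n=F_\n$. This contradiction shows that $\CC_{j+1}$ has infinite rank. By Proposition \ref{dich}, $P(\n,M)=\U\cdot\Ann_\n M$. For $j=3$ this formula is trivial.

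Conversely, let $P$ be primitive of level zero. Let $j$ be the largest index such that $\CC_j$ has finite rank $n$ in $\U/P$, and let $\n=\n_j$. By Proposition \ref{dich}, $P=\U P_\n$. It remains to find an evaluation module $M$ with $\Ann_\n M=P_\n$. If $j=0$, take $M=\C$.

Let $j\ge1$. Call an $L$-module killed by $P_\n$ \emph{faithful} if its annihilator in $B_\n$ is zero. This annihilator is always a stable ideal. So if a module is faithful, then for each submodule, either that submodule or the quotient by it is faithful.

\smallskip\noindent\emph{Step 1: a faithful noetherian module.}
Take $s$ as in Section 4.2 and any $\bp\notin\Delta_n$. Put $L^{(s)}=\bigcap_iL_{p_i}^{(s)}$, $\Lambda_i=\U(\h_{p_i}^s)$ and $\Lambda=\bigotimes\Lambda_i$. By the Chinese remainder theorem, $L/L^{(s)}=\bigoplus_iL/L_{p_i}^{(s)}$, and $\n\cap L^{(s)}$ is spanned by elements of the $a(\mathfrak i^s)$ with $a\in\CC_j$ basic. Comparing associated graded spaces gives
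\[Y:=\U/\U L^{(s)}=\bigotimes_iT_{p_i}(\Lambda_i)=\C[d]^{\ot n}\ot\Lambda.\]
This is a $(\U,\Lambda)$-bimodule. It is noetherian over $\U$, since its associated graded module is the polynomial ring $S(L/L^{(s)})$.

By the PBW theorem, $Y/P_\n Y$ contains the $\n$-module
\[\U(\n)\big/\big(P_\n+\U(\n)(\n\cap L^{(s)})\big).\]
By Proposition \ref{cover}(3), $\M_\bp$ is a quotient of a direct sum of copies of this module. The same proposition now gives
\begin{equation}\label{faith}
P_\n=\Ann_\n(Y/P_\n Y).
\end{equation}
This step used only that $P$ is prime.

\smallskip\noindent\emph{Step 2: a critical bimodule.}
Call a faithful bimodule \emph{critical} if no proper quotient bimodule is faithful. Every nonzero sub-bimodule of a critical bimodule is again critical. Since $Y$ is noetherian, $Y/P_\n Y$ has a critical quotient $\ov Y$. Let $Q\subset\Lambda$ be its right annihilator.

Suppose that an ideal $\fb\subset\Lambda$ kills a sub-bimodule $K\ne0$ of $\ov Y$. Some nonzero stable ideal $I$ has $I\ov Y\subset K$. Then $I$ kills the sub-bimodule $\ov Y\fb$, so $\ov Y\fb=0$. Thus every nonzero sub-bimodule has right annihilator $Q$. It follows that $Q$ is prime, and so is each $Q_i=Q\cap\Lambda_i$.

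Number the points so that $Q_i$ satisfies Lemma \ref{cond}(i) exactly when $i\le r$, and let $\fc_i$ be the corresponding ideals. For $i>r$ we have $\Lambda_i/Q_i=V_i\ot V_i^*$, the endomorphism algebra of an exceptional module $V_i$. Hence
\[\Lambda/Q=C\ot\bigotimes_{i>r}(V_i\ot V_i^*),\]
where $C$ is a prime quotient of $\bigotimes_{i\le r}\Lambda_i$. For $i>r$, filter $T_{p_i}(V_i)$ by a composition series, and take the first nonzero term of the induced filtration of $\ov Y$. This term is a quotient $Y'/K$, where
\[Y'=\big(\C[d]^{\ot r}\ot C\big)\ot\bigotimes_{i>r}(M_i\ot V_i^*)\]
and the $M_i$ are point modules.

We claim that $K=0$. The product $\fc$ of the $\fc_i$ is a nonzero ideal of $C$. By Lemmas \ref{sep} and \ref{cond}, $K$ is stable under $\A^{\ot r}\ot\fc$. It is also stable under $L$ acting on each $M_i$, and under the right action of $\Lambda$. If an element of $K$ has a nonzero coefficient $c\in C$, the density theorem gives $K\supset Y'\fa$, where $\fa=\fc\,c\,C$ is a nonzero ideal of $C$. This is impossible, because $Y'/K$ has right annihilator $Q$. So $K=0$, and $Y'$ is critical.

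\smallskip\noindent\emph{Step 3: $C$ is countably separated.}
Since $P=\U P_\n$, we have $B=\bigoplus_\beta y_\beta B_\n$, where the $y_\beta$ are PBW monomials in a complement of $\n$. For a stable ideal $I$ of $B_\n$, the space $\bigoplus y_\beta I$ is an ideal of $B$. Apply Lemma \ref{count} to $B$ and take coefficients. We get a countable set $\Sigma\subset B_\n\setminus\{0\}$ that meets every nonzero stable ideal.

For each $b\in\Sigma$, choose a nonzero coefficient $c_b\in C$ of some element of $bY'$. If $\fa$ is a nonzero ideal of $C$, then $Y'/Y'\fa$ is not faithful. So it is killed by some $b\in\Sigma$, and then $c_b\in\fa$. Thus $C$ is countably separated.

By Lemma \ref{prod}, $C=\bigotimes_{i\le r}\Lambda_i/Q_i$ with $Q_i=\Ann V_i$ and $V_i$ irreducible. For $i\le r$, the module $M_i=T_{p_i}(V_i)$ is irreducible and has the same annihilator as $T_{p_i}(\Lambda_i/Q_i)$. The annihilator of a tensor product depends only on the annihilators of its factors. Therefore
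\[P_\n=\Ann_\n Y'=\Ann_\n(M_1\ot\cdots\ot M_n),\]
as required. \qed

\subsection{Proof of Theorem \ref{th3}}
(1) The condition is sufficient by Theorem \ref{th2}. Conversely, let $P(\n,M)=P(\n',M')$. The first part of Section 5.3 shows that the ranks of the $\CC_j$ determine $\n$. So $\n=\n'$ and $\Ann_\n M=\Ann_\n M'$. We may assume $n\ge n'$ and $n\ge1$. Let $\bp$ be the tuple of points of $M$, and put $\fp_i=\Ann_\n M_i$ and $\fp'_l=\Ann_\n M_l'$.

A stable ideal $I\not\subset\fp_i$ satisfies $IM_i=M_i$. So we can choose $u_i\in\U(\n)\setminus\fp_i$ lying in every $\fp'_l$ that is not contained in $\fp_i$. As $M_i$ has no nonzero $\n$-invariants, there is a basic field $a_i$ with values in $\n$ such that $\gamma_i=a_iu_i$ is nonzero on $M_i$.

We claim that there are $G\in\R_n$ with $G(\bp)\ne0$ and a linear map $\Gamma:\R_n\to\U(\n)$ with the following properties. If $n'<n$, then $\Gamma$ acts as zero on $M'$. On $M$, and on $M'$ if $n'=n$, it acts as
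\begin{equation}\label{perm}
\sum_{\sigma\in S_n}\big(\gamma_{\sigma(1)}\ot\cdots\ot\gamma_{\sigma(n)}\big)G,
\end{equation}
where $\gamma_i$ carries the $i$-th variable.

By multilinearity, and after multiplying together the functions $G$ obtained, we may assume that each $u_i$ is a product of values of fields. Replace these values by the fields themselves, in new variables. Then $\gamma_1\cdots\gamma_n$ becomes a product $\Phi$ of fields, whose variables form a partition $\lambda_0$ with $n$ blocks.

On $M$ or $M'$, the product $\Phi$ acts as a sum of terms, indexed by the assignments of its fields to the tensor factors. Each assignment gives a partition $\lambda$ with at most $n$ blocks. By \eqref{act2}, its term is supported on the set $\Delta_\lambda$ where the variables in each block coincide. If $\lambda\ne\lambda_0$, then $\lambda$ joins two blocks of $\lambda_0$. So forgetting the new variables maps $\Delta_\lambda\cap\Delta_{\lambda_0}$ into $\Delta_n$.

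By the Nullstellensatz, some $G\in\R_n$ with $G(\bp)\ne0$ is a sum $H+H'$, where $H$ kills the terms with $\lambda\ne\lambda_0$ and $H'$ kills those with $\lambda=\lambda_0$. Evaluating the new variables in $\Phi H$ at the original functions gives $\Gamma$. This proves the claim.

On a vector of $M$, the terms of \eqref{perm} are supported at the $n!$ distinct permutations of $\bp$. The term with $\sigma=1$ is nonzero on a suitable vector, because $G(\bp)\ne0$. So $\Gamma$ is nonzero on $M$, and hence on $M'$. Therefore $n'=n$, and for some $\sigma$ we have $u_{\sigma(l)}\notin\fp'_l$ for all $l$. This means $\fp'_l\subset\fp_{\sigma(l)}$. By symmetry, there is also a permutation $\sigma'$ with $\fp_i\subset\fp'_{\sigma'(i)}$ for all $i$. Following the cycles of $\sigma\sigma'$ shows that all these inclusions are equalities.

(2) Sufficiency was noted in Section 3.1. Suppose that $T_p(V)$ and $T_p(V')$ have the same annihilator, and let $Q$ and $Q'$ be the annihilators of $V$ and $V'$. Lemma \ref{cond}(i) holds for $Q\cap Q'$, and we work modulo this ideal. For $c\in\fc$, the operator $1\ot c$ comes from $\U$. So $c\in Q$ if and only if $c\in Q'$, and hence $\fc\cap Q=\fc\cap Q'=0$. Thus $\fc Q=\fc Q'=0$, while $\fc$ lies in neither ideal. By primeness, $Q=Q'$. \qed

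\subsection{Proof of the corollaries}
Consider an ascending chain of prime ideals. The ranks can only decrease along it. So we may assume that the largest index $j$ of finite rank, and that rank $n$, are constant. Each member of the chain is $\U P_\n$, by Proposition \ref{dich}. If $j=0$, the chain stops because $\U(Z)$ is noetherian. If $j\ge1$, one value of $s$ serves for the whole chain. The submodules $P_\n Y$ of the noetherian module $Y$ stabilize, and so does the chain, by \eqref{faith}. This proves Corollary \ref{acc}.

Now let $L=\Vir$. The zero ideal of $\U(\W)$ comes from $\n=Z$, and the other primitive ideals come from $\n=L$. There are two exceptional modules, the trivial module and the tangent line. By \cite{R}, the module induced from the tangent line is irreducible, and it is the only nontrivial composition factor of $T_p(\C)$. So the nontrivial point modules are the $T_p(V)$ with $V$ irreducible and nontrivial. The bijection in Corollary \ref{witt} now follows from Theorems \ref{th2} and \ref{th3}.

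The Lie algebras $\h^s$ are solvable. For a finite-dimensional solvable Lie algebra, every primitive ideal is completely prime and is the annihilator of an irreducible module induced from a character of a subalgebra \cite{D1}. Choose the $V_i$ of this form. By the Chinese remainder theorem, $\bigotimes T_{p_i}(V_i)$ is induced from a character of the intersection of the corresponding subalgebras of $\W$. The quotient of $\U(\W)$ by its annihilator embeds in $\A^{\ot n}\ot\bigotimes_i(\Lambda_i/Q_i)$. The second factor is a primitive quotient of $\U(\bigoplus\h^s_{p_i})$, hence a domain. So the whole algebra is a domain, which completes the proof of Corollary \ref{witt}. \qed

\end{document}
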